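\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\Q{{\bf Q}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\F{{\mathcal F}}
\def\1{{\bf 1}}
\def\ee{\mathrm{e}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf $L^p$ estimates for Gaussian multiplicative chaos}
\smallskip
\centerline{\Large\bf with an arbitrary kernel}

\bigskip\bigskip

{\leftskip=1.5truecm \rightskip=1.5truecm \small

\noindent{\slshape\bfseries Abstract.} The additive martingale of a branching random walk or of a log-correlated field is analysed through $L^p$ estimates which rest on a tree structure. We show that, for Gaussian weights, no such structure is needed. Take any Gaussian field and any reference measure. If the martingale has a non-zero limit at the parameter $\gamma$, then, after a deterministic reweighting, it is bounded in $L^p$ at the parameter $\gamma/\sqrt p$, for every $p>1$. The exponent is optimal. The case $p=2$ proves the necessity half of Kahane's capacity conjecture. It determines the critical parameter of every Gaussian chaos from its covariance up to a factor $\sqrt2$, which cannot be improved. We also prove a sharp monotonicity formula for moments, and show that for stationary fields every Seneta--Heyde limit of a vanishing martingale has a finite moment of order $p>0$ exactly when $p<1$. The method extends to complex chaos and to non-Gaussian directed polymers on arbitrary graphs.

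}

\bigskip

\tableofcontents

\section{Introduction}

Fragmentation processes, branching random walks, multiplicative chaos and directed polymers are all studied through their additive martingale. This is an average of exponential weights over a space of rays, points or paths, and it depends on a parameter $\gamma$. Its limit is non-zero below a critical value $\gamma_c$ and zero above it. For trees and logarithmic kernels the limit is zero at $\gamma_c$ as well, and multiplication by the square root of time restores a non-trivial limit. This Seneta--Heyde scaling was proved in \cite{AS} for branching random walks, in \cite{DRSV} for Gaussian chaos and in \cite{KM} for fragmentations; see \cite{BM,Lac,LNPZ} for later work on the critical case.

Kyprianou and Madaule \cite{KM} proposed to treat all of these models by one scheme, a change of measure followed by an $L^p$ estimate. In each of their examples the estimate comes from sorting the mass according to the time at which it separates from a marked ray. It therefore requires a tree, or a covariance that imitates one. Kahane's theory \cite{Kah85}, however, makes sense for a general covariance $K$, and there even the first question has remained unanswered: for which $K$ is the limit non-zero? The second moment gives a sufficient condition, namely finite energy for the kernel $\ee^{\gamma^2K}$. For logarithmic kernels the true threshold is that of $\ee^{\gamma^2K/2}$, and Kahane conjectured that this smaller kernel decides the matter in general. Sato and Tamashiro \cite{ST} showed that his condition is not sufficient. The question of necessity was taken up by Shamov \cite{Sha}, who proved that the kernel of a non-degenerate chaos has polynomial moments with respect to an equivalent measure. We know of no general result that gives an exponential moment of $K$, or a moment of the martingale of order greater than one.

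The purpose of this paper is to prove both, with the best possible constants. The range of moments $p<(\gamma_c/\gamma)^2$, found for trees by Kahane and Peyri\`ere \cite{KP}, turns out to be available for every Gaussian field once the reference measure is suitably reweighted. In particular Kahane's condition is necessary, and $L^p$ estimates always reach the critical point.

The proof is short. Under the usual change of measure, non-degeneracy only tells us that the martingale is tight. We apply the Ornstein--Uhlenbeck operator to the Gibbs density at the parameter $\gamma$ and use the result as a partition of unity at a smaller parameter. Gaussian isoperimetry then turns tightness into a moment. The smoothing step is in the spirit of the converse coding theorems of Liu, van Handel and Verd\'u \cite{LHV}, which sharpen the blowing-up method of \cite{AGK}.

Section \ref{s:not} fixes the setting and Section \ref{s:main} states the results. Section \ref{s:tech} contains preliminaries, and the proofs are in Section \ref{s:proofs}. Section \ref{s:models} gives the examples that show optimality, then treats complex chaos and directed polymers. The classical inequalities that we use are stated in the Appendix.

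\section{Notations and definitions}\label{s:not}

Let $(T,\mu)$ be a standard Borel probability space. Let $\xi=(\xi_i)_{i\in\N}$ be the coordinates on $\Omega=\R^\N$, which under $\P$ are independent standard Gaussian variables. Fix sets $\emptyset=I_0\subset I_1\subset\cdots$ with union $\N$, and put $\F_n:=\sigma(\xi_i:i\in I_n)$. Let $a_i:T\to\R$ be measurable functions such that
\[
a^{(n)}(t):=(a_i(t)\1_{\{i\in I_n\}})_{i\in\N}\in\ell^2,\qquad t\in T,\ n\geq0 .
\]
The field and its covariance are
\[
X_n(t):=\sum_{i\in I_n}a_i(t)\xi_i,\qquad K_n(s,t):=\langle a^{(n)}(s),a^{(n)}(t)\rangle ,
\]
where we take a jointly measurable version of $X_n$. We assume neither positivity nor continuity. The setting contains Kahane's $\sigma$-positive kernels, the star-scale fields of \cite{DRSV,KM}, and, with $I_n=\{1,\dots,n\}$, the generalised fields of \cite{Sha}.

For $\gamma\in\R$ and $0\leq w\in L^1(\mu)$, define
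\begin{equation}
\begin{gathered}
e_n^\gamma(t):=\ee^{\gamma X_n(t)-\gamma^2K_n(t,t)/2},\\
M_n^\gamma(w):=\int_T w\,e_n^\gamma\,d\mu,\qquad W_n(\gamma):=M_n^\gamma(1).
\end{gathered}
\end{equation}
These are non-negative martingales, and $W_n(\gamma)$ is the {\it additive martingale}. Their almost sure limits are denoted by the index $\infty$. We call $\gamma\geq0$ {\it non-degenerate} if $\P(W_\infty(\gamma)>0)>0$. By a result of Kahane \cite{Kah87}, reproved in Lemma \ref{l:reg}, there is a measurable set $R(\gamma)\subset T$ such that
\begin{equation}\label{regular}
\E\big(M^\gamma_\infty(w)\big)=\int_{R(\gamma)}w\,d\mu,\qquad 0\leq w\in L^1(\mu).
\end{equation}
Thus $\gamma$ is non-degenerate if and only if $\mu(R(\gamma))>0$, and $W_n(\gamma)$ is uniformly integrable if and only if $\mu(R(\gamma))=1$.

A {\it weight} is a measurable function $w:T\to[0,1]$ with $\int w\,d\mu>0$. The critical parameter and the $L^p$ thresholds, $p>1$, are
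\begin{align*}
\gamma_c&:=\sup\{\gamma\geq0:\gamma\text{ is non-degenerate}\},\\
\gamma_p&:=\sup\Big\{\gamma\geq0:\sup_n\E\big(M_n^\gamma(w)^p\big)<\infty\text{ for some weight }w\Big\}.
\end{align*}
The threshold $\gamma_2$ can be read from the covariance. Indeed, define the {\it energy}
\begin{equation}
\mathcal I(c,w):=\sup_n\iint \ee^{cK_n(s,t)}w(s)w(t)\,\mu(ds)\mu(dt),\qquad c\geq0 .
\end{equation}
Then
\begin{equation}\label{second}
\sup_n\E\big(M_n^\gamma(w)^2\big)=\mathcal I(\gamma^2,w).
\end{equation}
If $K_n$ converges in measure to a kernel $K$, then by Fatou's lemma $\mathcal I(c,w)$ is at least the energy of $w\mu$ for the kernel $\ee^{cK}$. The two are equal in the $\sigma$-positive case.

Finally, we call the field {\it stationary} if $T$ is a compact metrisable group, $\mu$ is its Haar measure, and each $X_n-X_{n-1}$ has a continuous version whose law is invariant under left translations.

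\section{Main results}\label{s:main}

The first theorem is the general $L^p$ estimate.

\begin{theorem}\label{t:Lp}
Let $\gamma>0$ be non-degenerate. There is a weight $w$, strictly positive almost everywhere on $R(\gamma)$, such that
\begin{equation}\label{mainbound}
\sup_n\E\Big(M_n^{\gamma/\sqrt p}(w)^p\Big)\leq C_p\qquad\text{for every }p>1,
\end{equation}
where $C_p<\infty$ depends only on $p$. For a stationary field, $w$ is constant. Moreover, for every field,
\begin{equation}\label{thresholds}
\gamma_p\leq\gamma_c\leq\sqrt p\,\gamma_p\quad(p>1),\qquad\text{and hence}\qquad \gamma_c=\lim_{p\downarrow1}\gamma_p .
\end{equation}
\end{theorem}

The upper bound in (\ref{thresholds}) is an equality for the Gaussian branching random walk; see Section \ref{ss:examples}. Some weight is needed in general. For example, if $T=\{1,2,\dots\}$, $\mu(\{t\})=2^{-t}$ and $X_n(t)=t\xi_1$ for $n\geq1$, then for $\gamma>0$ the martingale $W_n(\gamma)$ is uniformly integrable but has no moment of order $p>1$. Beyond trees and logarithmic kernels, moments of order greater than one throughout the subcritical phase have been obtained for directed polymers, by means of their Markov structure \cite{Junk,BLM}.

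The case $p=2$ answers the question of necessity in Kahane's conjecture.

\begin{theorem}\label{t:cap}
If $\gamma$ is non-degenerate, then $\mathcal I(\gamma^2/2,w)<\infty$ for some weight $w$. If $W_n(\gamma)$ is uniformly integrable, then $w\mu$ can be taken equivalent to $\mu$. Consequently
\begin{equation}\label{sandwich}
\gamma_2\leq\gamma_c\leq\sqrt2\,\gamma_2 .
\end{equation}
In particular, a Gaussian field has a non-degenerate chaos for some $\gamma>0$ if and only if $\mathcal I(c,w)<\infty$ for some $c>0$ and some weight $w$.
\end{theorem}

Both ends of (\ref{sandwich}) are attained, so $\gamma_2$ alone cannot locate $\gamma_c$ within a smaller factor. For a $\sigma$-positive kernel, the theorem says that if $T$ has zero capacity for $\ee^{\gamma^2K/2}$, then the chaos vanishes whatever the reference measure. Because the constant $1/2$ itself is reached, this includes the vanishing of the log-correlated martingale at $\gamma^2=2d$, which is what makes a Seneta--Heyde norming necessary.

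The next result is an inequality at fixed $n$, with constant one. It covers moments on both sides of $p=1$.

\begin{theorem}\label{t:mono}
Let $\gamma>0$, $n\geq1$ and $0<\alpha<p$ with $\alpha,p\neq1$. There is a probability density $w$ on $(T,\mu)$ such that
\begin{equation}\label{mono}
\Big[\E\Big(M_n^{\gamma\sqrt{\alpha/p}}(w)^p\Big)\Big]^{\frac1{p-1}}\leq\Big[\E\big(W_n(\gamma)^\alpha\big)\Big]^{\frac1{\alpha-1}}.
\end{equation}
For a stationary field one can take $w=1$. In that case the function
\[
p\longmapsto\frac1{p-1}\log\E\big(W_n(\gamma/\sqrt p)^p\big)
\]
is non-increasing on $(0,\infty)\setminus\{1\}$.
\end{theorem}

Equality holds when $T$ is a single point. The relation between exponent and parameter is the one in Janson's hypercontractivity theorem for holomorphic functions \cite{Jan}. For a stationary field, the choice $p=2$ bounds every fractional moment by an explicit integral:
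\begin{equation}
\E\big(W_n(\gamma)^\alpha\big)\leq\Big(\iint\ee^{\alpha\gamma^2K_n/2}\,d\mu\,d\mu\Big)^{\alpha-1},\qquad 0<\alpha<1 .
\end{equation}

At $\gamma=\gamma_c$ the range $p<(\gamma_c/\gamma)^2$ becomes $p<1$. For logarithmic kernels these are known to be the finite positive moments of the Seneta--Heyde limit \cite{DRSV}. Our last main result shows that this depends neither on the kernel nor on the norming.

\begin{theorem}\label{t:SH}
Let the field be stationary and let $\gamma>0$. Suppose that, for some constants $c_n>0$, the sequence $c_nW_n(\gamma)$ converges in probability to a finite random variable $W'$ with $\P(W'>0)>0$. Then:
\begin{itemize}
\item[(i)] for every $p\in(0,1)$, $\E((W')^p)<\infty$ and the convergence holds in $L^p$;
\item[(ii)] the function $x\mapsto\E(W'\1_{\{W'\leq x\}})$ is slowly varying at infinity;
\item[(iii)] if $W_\infty(\gamma)=0$ almost surely, then $\E(W')=\infty$.
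\end{itemize}
\end{theorem}

The existence of the norming is a hypothesis here. We do not know whether, for every stationary field, it forces $\gamma\leq\gamma_c$.

\section{Technical considerations for Gaussian chaos}\label{s:tech}

In this section $\gamma>0$ is fixed, and we omit it from the notation when no confusion can arise.

\subsection{Change of measures}

For $t\in T$, let $\P_t$ be the law of $(\xi_i+\gamma a_i(t))_{i\in\N}$. The point $t$ plays the part of the spine in \cite{Lyo}, or of the tagged fragment in \cite{KM}. By the Cameron--Martin theorem, $\P_t$ has density $e_n(t)$ on $\F_n$. Hence, for every $\F_n$-measurable $F\geq0$, we have the many-to-one formula
\begin{equation}\label{mto}
\E\big(M_n(w)F\big)=\int_Tw(t)\,\E_t(F)\,\mu(dt).
\end{equation}

\begin{Lemma}\label{l:reg}
There is a measurable set $R(\gamma)$ for which (\ref{regular}) holds and
\[
\P_t\Big(\sup_nW_n<\infty\Big)=\1_{R(\gamma)}(t)\qquad\text{for $\mu$-almost every }t.
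\]
\end{Lemma}

\noindent{\it Proof of Lemma \ref{l:reg}.} Put $\Gamma:=\{\sup_nW_n<\infty\}$ and $h(t):=\P_t(\Gamma)$. By (\ref{mto}), the measure $\Q_w:=\int w(t)\P_t\,\mu(dt)$ has density $M_n(w)$ on $\F_n$. We use the Lebesgue decomposition along a filtration, as in \cite{Lyo}. The absolutely continuous part of $\Q_w$ has density $M_\infty(w)$, and that of $\Q_1$ is $\Q_1(\,\cdot\cap\Gamma)$. If $w$ is bounded, then $\Q_w\leq\|w\|_\infty\Q_1$. Since $\P(\Gamma)=1$, the absolutely continuous part of $\Q_w$ is then $\Q_w(\,\cdot\cap\Gamma)$. Therefore
\begin{equation}\label{hformula}
\E\big(M_\infty(w)\big)=\int wh\,d\mu .
\end{equation}
Both sides are continuous in $L^1(\mu)$, so this holds for all $0\leq w\in L^1(\mu)$.

It remains to show that $h\in\{0,1\}$ almost everywhere. By (\ref{hformula}), $h$ is unchanged almost everywhere when $\mu$ is replaced by an equivalent finite measure. Fix $k$, condition on $\F_k$, and apply this remark to the field $(X_n-X_k)_{n\geq k}$ and the two measures $\mu$ and $e_k\mu$. We find that, for almost every $t$, the variable $\P_t(\Gamma\,|\,\F_k)$ is almost surely constant. This holds for every $k$, so L\'evy's zero-one law gives $h(t)\in\{0,1\}$. \hfill$\Box$

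\subsection{The Ornstein--Uhlenbeck operator}

Let $\xi'$ be an independent copy of $\xi$, and write $\E'$ for expectation over $\xi'$. For $\rho\in(0,1]$, put $\bar\rho:=\sqrt{1-\rho^2}$. For Borel $G\geq0$, define
\[
U_\rho G(\omega):=\E'\big(G(\rho\omega+\bar\rho\xi')\big),\qquad\omega\in\Omega .
\]
Displaying the dependence on the Gaussian sequence, we have, almost surely for each $t$,
\begin{equation}\label{factor}
e_n^\gamma(t;\rho\xi+\bar\rho\xi')=e_n^{\rho\gamma}(t;\xi)\,e_n^{\bar\rho\gamma}(t;\xi').
\end{equation}
In particular $U_\rho M_n^\gamma(w)=M_n^{\rho\gamma}(w)$. By Jensen's inequality, $\E(M_n^\gamma(w)^p)$ is therefore non-decreasing in $\gamma\geq0$ when $p\geq1$.

\subsection{Stationary fields}

For $k<n$, write $e_{k,n}:=e_n/e_k$. This field is independent of $\F_k$ under $\P$ and under each $\P_t$.

\begin{Lemma}\label{l:stat}
Let the field be stationary and fix $k\geq0$.
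\begin{itemize}
\item[(i)] The law of the sequence $(\int e_{k,n}\,d\mu)_{n>k}$ under $\P_t$ does not depend on $t$.
\item[(ii)] For any $n>k$, any $t\in T$ and any finite non-zero measure $\lambda$ on $T$, the function $s\mapsto\P_t(\int e_{k,n}\,d\lambda\leq\ee^s)$ is log-concave.
\end{itemize}
\end{Lemma}

\noindent{\it Proof of Lemma \ref{l:stat}.} Let $F$ be a bounded function of the terms of index at most $n$ in the sequence in (i). Then $F$ is unchanged by translations of the field, so $\E_t(F)=\E(e_{k,n}(t)F)$ does not depend on $t$.

For (ii), write $\log\int e_{k,n}\,d\lambda=g(X_n-X_k)$. The function $g$ is continuous on $C(T)$, and it is convex by H\"older's inequality. The sets $D_s:=\{g\leq s\}$ thus satisfy $\theta D_s+(1-\theta)D_{s'}\subset D_{\theta s+(1-\theta)s'}$ for $\theta\in(0,1)$. The law of $X_n-X_k$ under $\P_t$ is Gaussian, so (\ref{A:logconc}) applies. \hfill$\Box$

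\section{Proofs of Theorems \ref{t:Lp}--\ref{t:SH}}\label{s:proofs}

The first three theorems follow from two propositions. For fixed $n\geq1$ and $\gamma>0$, define
\[
G_t(\omega):=\frac1{W_n\big(\gamma;\,\omega+\gamma a^{(n)}(t)\big)},\qquad t\in T,\ \omega\in\Omega .
\]
The law of $G_t$ under $\P$ is the law of $1/W_n(\gamma)$ under $\P_t$.

\begin{Proposition}\label{p:spine}
Let $\rho\in(0,1)$ and $0\leq w\in L^1(\mu)$. For $p>1$,
\begin{equation}\label{spine}
\E\big(M_n^{\rho\gamma}(w)^p\big)\leq\int_Tw(t)^p\,\E\big((U_\rho G_t)^{1-p}\big)\,\mu(dt),
\end{equation}
with the convention $0\cdot\infty=0$. For $0<p<1$ the reverse inequality holds.
\end{Proposition}

\begin{Proposition}\label{p:iso}
Let $p>1$ and $\rho=1/\sqrt p$. There is a constant $C_p<\infty$ such that, for every Borel set $A\subset\Omega$ with $\P(A)\geq19/20$,
\begin{equation}
\E\big((U_\rho\1_A)^{1-p}\big)\leq C_p .
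\end{equation}
\end{Proposition}

For $\rho=1$ and $w=1$, (\ref{spine}) would be the identity $\E(W_n^p)=\int\E_t(W_n^{p-1})\mu(dt)$, from which the estimates of \cite{KM} start. That identity asks for a moment under $\P_t$. When $\rho<1$, Proposition \ref{p:iso} shows that a quantile is enough.

\bigskip

\noindent{\it Proof of Theorem \ref{t:Lp}.} Let $m(t)$ be the least integer $m\geq1$ such that
\[
\P_t\Big(\sup_nW_n(\gamma)\leq m\Big)\geq\frac{19}{20},
\]
with $m(t)=\infty$ if there is none, and put $w:=1/m$. By Lemma \ref{l:reg}, $w>0$ almost everywhere on $R(\gamma)$, so $w$ is a weight. For a stationary field it is constant, by Lemma \ref{l:stat} (i) with $k=0$.

Fix $n$ and $p>1$, and let $\rho=1/\sqrt p$. If $w(t)>0$, the set $A_t:=\{G_t\geq w(t)\}$ has probability at least $19/20$, and $G_t\geq w(t)\1_{A_t}$. The two propositions give
\[
\E\big(M_n^{\gamma/\sqrt p}(w)^p\big)\leq\int_{\{w>0\}}w^p\,w^{1-p}\,C_p\,d\mu\leq C_p .
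\]
This proves (\ref{mainbound}), and with it $\gamma_c\leq\sqrt p\,\gamma_p$. Conversely, if $M_n^\gamma(w)$ is bounded in $L^p$ for some weight $w$, then $\E(W_\infty(\gamma))\geq\E(M^\gamma_\infty(w))=\int w\,d\mu>0$. Hence $\gamma_p\leq\gamma_c$. \hfill$\Box$

\bigskip

\noindent{\it Proof of Theorem \ref{t:cap}.} Take $p=2$ in Theorem \ref{t:Lp} and use (\ref{second}). In the uniformly integrable case $\mu(R(\gamma))=1$, so $w>0$ almost everywhere. \hfill$\Box$

\bigskip

\noindent{\it Proof of Theorem \ref{t:mono}.} Denote the right-hand side of (\ref{mono}) by $\Delta$. We may assume that $\Delta<\infty$. Put $d(t):=[\E(G_t^{1-\alpha})]^{1/(1-\alpha)}$. By (\ref{mto}),
\[
\int d(t)^{1-\alpha}\mu(dt)=\E\big(W_n(\gamma)^\alpha\big),\qquad \int\E(G_t)\,\mu(dt)=1 .
\]
Since $1-\alpha<1$, the power mean inequality gives $d(t)\leq\E(G_t)$. Thus $0<d<\infty$ almost everywhere, and a second use of the same inequality gives
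\[
\Delta^{-1}\leq z:=\int d(t)\,\mu(dt)\leq1 .
\]
Let $w:=d/z$ and $\rho:=\sqrt{\alpha/p}$. Reverse hypercontractivity (\ref{A:rev}), with exponents $1-p<1-\alpha<1$, yields
\[
\big[\E\big((U_\rho G_t)^{1-p}\big)\big]^{\frac1{1-p}}\geq d(t).
\]
If $p>1$, Proposition \ref{p:spine} now gives
\[
\E\big(M_n^{\rho\gamma}(w)^p\big)\leq\int w(t)^pd(t)^{1-p}\mu(dt)=z^{1-p}\leq\Delta^{p-1}.
\]
If $p<1$, both inequalities in this display are reversed. In either case (\ref{mono}) follows on taking the power $1/(p-1)$. For a stationary field $d$ is constant, so $w=1$. The monotonicity statement is then (\ref{mono}) with $\gamma/\sqrt\alpha$ in place of $\gamma$. \hfill$\Box$

\subsection{A partition of unity}

\noindent{\it Proof of Proposition \ref{p:spine}.} Write $a(t)$ for $a^{(n)}(t)$. Apply $U_\rho$ to the Gibbs density at the parameter $\gamma$, and set
\[
\psi(t):=\E'\left(\frac{e_n^\gamma(t;\rho\xi+\bar\rho\xi')}{W_n(\gamma;\rho\xi+\bar\rho\xi')}\right).
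\]
Since $0<W_n(\gamma)<\infty$ almost surely, $\psi$ is almost surely a positive probability density on $(T,\mu)$.

We compute $\psi$ by means of (\ref{factor}). By the Cameron--Martin theorem, the factor $e_n^{\bar\rho\gamma}(t;\xi')$ shifts $\xi'$ by $\bar\rho\gamma a(t)$. The argument of $W_n$ becomes
\[
\rho\xi+\bar\rho\xi'+\bar\rho^{\,2}\gamma a(t)=\rho\big(\xi-\rho\gamma a(t)\big)+\bar\rho\xi'+\gamma a(t).
\]
Therefore
\begin{equation}\label{psi}
\psi(t)=e_n^{\rho\gamma}(t)\;(U_\rho G_t)\big(\xi-\rho\gamma a(t)\big).
\end{equation}
Let $p>1$. Jensen's inequality for the probability measure $\psi\mu$, followed by (\ref{psi}), gives
\begin{align*}
M_n^{\rho\gamma}(w)^p&=\left(\int\frac{w\,e_n^{\rho\gamma}}{\psi}\,\psi\,d\mu\right)^p\leq\int\big(w\,e_n^{\rho\gamma}\big)^p\psi^{1-p}\,d\mu\\
&=\int w(t)^p\,e_n^{\rho\gamma}(t)\,\Big[(U_\rho G_t)\big(\xi-\rho\gamma a(t)\big)\Big]^{1-p}\mu(dt).
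\end{align*}
Under the probability $e_n^{\rho\gamma}(t)\cdot\P$, the sequence $\xi-\rho\gamma a(t)$ has law $\P$. Taking expectations therefore gives (\ref{spine}). For $0<p<1$, Jensen's inequality is reversed and nothing else changes. \hfill$\Box$

\subsection{Negative moments and isoperimetry}

For $\rho<1/\sqrt p$, the bound in Proposition \ref{p:iso} would follow from (\ref{A:rev}). At $\rho=1/\sqrt p$ that inequality says nothing about indicator functions, and we use isoperimetry instead. Let $\Phi$ be the standard normal distribution function.

\bigskip

\noindent{\it Proof of Proposition \ref{p:iso}.} Put $D:=U_\rho\1_A$, $B:=\{D\geq\Phi(1)\}$ and
\[
L:=\rho/\bar\rho=(p-1)^{-1/2}.
\]
We have $\E(1-D)\leq1/20$ and $1-\Phi(1)>1/10$, so Markov's inequality gives $\P(B)\geq1/2$.

Let $b\in B$ and $h\in\ell^2$ with $|h|\leq r$. The set $A':=\{x:\rho b+\bar\rho x\in A\}$ has probability $D(b)\geq\Phi(1)$. By the shift inequality (\ref{A:shift}),
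\[
D(b+h)=\P(\xi+Lh\in A')\geq\Phi(1-Lr).
\]
The isoperimetric inequality (\ref{A:iso}), applied to $B$, now shows that
\[
\P\big(D<\Phi(1-Lr)\big)\leq1-\Phi(r),\qquad r\geq0 .
\]
In other words, $D$ stochastically dominates $\Phi(1-LN^+)$, where $N$ is a standard normal variable. It follows that
\[
\E(D^{1-p})\leq C_p:=\frac12\Phi(1)^{1-p}+\frac1{\sqrt{2\pi}}\int_0^\infty\Phi(1-Lr)^{1-p}\,\ee^{-r^2/2}\,dr .
\]
To see that $C_p$ is finite, recall that $\Phi(-x)\geq c(1+x)^{-1}\ee^{-x^2/2}$ for $x\geq0$, and that $(p-1)L^2=1$. For $r\geq1/L$, the integrand is at most a constant times
\[
r^{p-1}\exp\Big(\frac{(r-1/L)^2}2-\frac{r^2}2\Big)=r^{p-1}\exp\Big(\frac1{2L^2}-\frac rL\Big),
\]
which is integrable. \hfill$\Box$

\subsection{Seneta--Heyde limits}

\noindent{\it Proof of Theorem \ref{t:SH}.} We omit $\gamma$ from the notation. For $0\leq k<n$, let
\[
Z_{k,n}:=c_n\int e_{k,n}\,d\mu,\qquad A_k:=\sup_t|\log e_k(t)| .
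\]
These variables are independent, $\E(\ee^{A_k})<\infty$ by Fernique's theorem, and
\begin{equation}\label{compare}
\ee^{-A_k}Z_{k,n}\leq c_nW_n\leq\ee^{A_k}Z_{k,n}.
\end{equation}
Define
\[
u_{k,n}(s,t):=c_n\P_t\big(c_nW_n\leq\ee^s\,\big|\,\F_k\big),\qquad v_{k,n}(s):=c_n\P_t\big(Z_{k,n}\leq\ee^s\big),
\]
where the conditional probability is computed by freezing $X_k$. By Lemma \ref{l:stat}, $u_{k,n}(\cdot,t)$ is log-concave and $v_{k,n}$ does not depend on $t$. Averaging over $t$, we get
\begin{equation}\label{vbound}
v_{k,n}(s)=\E\big(Z_{k,n}\1_{\{Z_{k,n}\leq\ee^s\}}\big)\leq\ee^s .
\end{equation}
Moreover, (\ref{compare}) gives
\begin{equation}\label{uv}
v_{k,n}(s-A_k)\leq u_{k,n}(s,t)\leq v_{k,n}(s+A_k),
\end{equation}
and the conditional form of (\ref{mto}) reads
\begin{equation}\label{Ykn}
Y_{k,n}(s):=\E\big(c_nW_n\1_{\{c_nW_n\leq\ee^s\}}\,\big|\,\F_k\big)=\int u_{k,n}(s,t)\,e_k(t)\,\mu(dt).
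\end{equation}
If $\ee^s$ is not an atom of $W'$, then, as $n\to\infty$, bounded convergence shows that $Y_{k,n}(s)$ tends in $L^1$ to
\[
Y_k(s):=\E\big(W'\1_{\{W'\leq\ee^s\}}\,\big|\,\F_k\big).
\]

(i) Fix $\varepsilon\in(0,1-p)$. Choose $s$ such that $\P(0<W'\leq\ee^s)>0$ and neither $\ee^s$ nor $\ee^{s+1}$ is an atom of $W'$. On the event $\{0<W'\leq\ee^s\}$, both $Y_k(s)$ and $Y_k(s+1)$ tend to $W'$ as $k\to\infty$. We can therefore fix $k$ and $a>0$ such that
\[
\P\big(A_k\leq a,\ Y_k(s+1)<\ee^\varepsilon Y_k(s)\big)>0 .
\]
For all large $n$, the same is true with $Y_{k,n}$ in place of $Y_k$. For such $n$, (\ref{Ykn}) provides a realisation of $X_k$ with $A_k\leq a$ and a point $t$ such that
\[
u_{k,n}(s+1,t)<\ee^\varepsilon u_{k,n}(s,t).
\]
By log-concavity, $u_{k,n}(r,t)\leq\ee^{\varepsilon(r-s)}u_{k,n}(s,t)$ for every $r\geq s+1$. Using (\ref{uv}) twice and then (\ref{vbound}), we obtain the deterministic bound
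\[
v_{k,n}(r)\leq u_{k,n}(r+a,t)\leq\ee^{\varepsilon(r+a-s)}v_{k,n}(s+a)\leq C\ee^{\varepsilon r},\qquad r\geq s+1,
\]
where $C$ does not depend on $n$. Hence $\P(\ee^{r-1}<Z_{k,n}\leq\ee^r)\leq C\ee^{1-(1-\varepsilon)r}$ for $r\geq s+1$, and $\E(Z_{k,n}^p)$ is bounded in $n$. By (\ref{compare}), so is $\E((c_nW_n)^p)$. This holds for every $p<1$, which gives (i) by uniform integrability.

(ii) Take $k=0$. The deterministic functions $Y_{0,n}=v_{0,n}=u_{0,n}(\cdot,t)$ are log-concave. They converge outside a countable set to the right-continuous function $Y_0$, which is therefore log-concave. For large $s$, $\log Y_0(s)$ is finite, concave and non-decreasing. Also $Y_0(s)\leq\ee^{(1-p)s}\E((W')^p)$ for every $p\in(0,1)$. The slope of $\log Y_0$ must then tend to zero. Thus $Y_0(s+b)/Y_0(s)\to1$ for every $b$, which is (ii).

(iii) Fix $k$. By (\ref{uv}) and (\ref{Ykn}),
\[
v_{k,n}(s-A_k)\,W_k\leq Y_{k,n}(s)\leq v_{k,n}(s+A_k)\,W_k .
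\]
Choose $s_j\uparrow\infty$ such that no $\ee^{s_j}$ is an atom of $W'$. Pass to a subsequence of $n$ along which, for every $j$, $v_{k,n}(s_j)$ converges and $Y_{k,n}(s_j)$ converges almost surely. Put $b_k:=\lim_j\lim_nv_{k,n}(s_j)\in[0,\infty]$. The functions $v_{k,n}$ are non-decreasing, so letting $n\to\infty$ and then $s=s_j\to\infty$ gives
\[
\E(W'\,|\,\F_k)=b_kW_k .
\]
If $\E(W')<\infty$, then $b_k=\E(W')$ for every $k$. In that case $W_\infty=W'/\E(W')$, which is not almost surely zero. \hfill$\Box$

\section{BRW, complex chaos and directed polymers}\label{s:models}

\subsection{Branching random walk and a product field}\label{ss:examples}

Two examples show that (\ref{thresholds}) and (\ref{sandwich}) are sharp as claimed.

For the first, let $b\geq2$ and let $T=(\mathbb Z/b\mathbb Z)^\N$ carry its uniform measure. Attach independent standard Gaussian variables to the finite words, and let $X_n(t)$ be their sum over the first $n$ prefixes of $t$. It is classical that $\gamma_c^2=2\log b$ \cite{KP}. Given a weight $w$, let $w_u$ be its integral over the cylinder of the word $u$. For $p>1$,
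\[
\E\big(M_n^\gamma(w)^p\big)\geq\ee^{p(p-1)\gamma^2n/2}\sum_{|u|=n}w_u^p\geq\Big(\int w\,d\mu\Big)^p\Big(b^{-1}\ee^{p\gamma^2/2}\Big)^{(p-1)n}.
\]
Hence $p\gamma_p^2\leq2\log b$, and $\gamma_c=\sqrt p\,\gamma_p$ for every $p>1$.

The second example is a product field of the kind considered in \cite{ST}. Let $T=\{0,1\}^\N$, with independent coordinates and $\mu(t_j=1)=j^{-2/3}$ for $j\geq1$. Take $I_n=\{1,\dots,n\}$ and $a_j(t)=t_j\sqrt{\log j}$. Then $W_n(\gamma)=\prod_{j\leq n}(1+D_j)$, where the variables
\[
D_j:=j^{-2/3}\Big(j^{-\gamma^2/2}\ee^{\gamma\sqrt{\log j}\,\xi_j}-1\Big)
\]
are independent and centred. Since $\E(D_j^2)=j^{-4/3}(j^{\gamma^2}-1)$, we have $\gamma_2^2\geq1/3$.

Now let $\gamma^2=1/3$. The event $\{0\leq\xi_j-2\gamma\sqrt{\log j}\leq(\log j)^{-1/2}\}$ has probability of order $j^{-2/3}(\log j)^{-1/2}$, and on it $D_j$ is of order $j^{-1/6}$. For large $j$, therefore,
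\[
1-\E\sqrt{1+D_j}=\tfrac12\E\Big(\big(\sqrt{1+D_j}-1\big)^2\Big)\geq\frac c{j\sqrt{\log j}} .
\]
It follows that $\E\sqrt{W_n(\gamma)}\to0$, so $\gamma$ is degenerate. By (\ref{mainbound}), every parameter below a non-degenerate one is non-degenerate. We conclude that $\gamma_c=\gamma_2=1/\sqrt3$.

\subsection{Complex chaos}

Assume here that $\sup_tK_n(t,t)<\infty$ for each $n$. Let $X'$ be the copy of $X$ built from $\xi'$. For real $\alpha$ and $\beta$, consider the martingale
\[
M_n^{\alpha,\beta}(w):=\int w(t)\exp\Big(\alpha X_n(t)+i\beta X'_n(t)-\tfrac12(\alpha^2-\beta^2)K_n(t,t)\Big)\mu(dt).
\]
For logarithmic kernels, Lacoin, Rhodes and Vargas \cite{LRV} found that its subcritical phase is an eye-shaped region, spanned by the disc of radius $\gamma_c/\sqrt2$ and the points $(\pm\gamma_c,0)$. The same region works for every kernel.

\begin{corollary}\label{c:complex}
Let $\gamma>0$ be non-degenerate, and let $w$ be the weight of Theorem \ref{t:Lp}. Suppose that $\alpha^2+\beta^2\leq\gamma^2/2$, or that $\gamma/2\leq|\alpha|<\gamma$ and $|\alpha|+|\beta|\leq\gamma$. Then $M_n^{\alpha,\beta}(w)$ converges almost surely and in $L^p$ for some $p>1$.
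\end{corollary}

\noindent{\it Proof of Corollary \ref{c:complex}.} Take $p=2$ in the first case and $p=\gamma/|\alpha|$ in the second. Then $p\in(1,2]$, and $\beta_*:=\beta/\sqrt{p-1}$ satisfies $\alpha^2+\beta_*^2\leq\gamma^2/p$. For real $b$, put
\[
F_b:=\int w(t)\,e_n^\alpha(t;\xi)\,e_n^b(t;\xi')\,\mu(dt).
\]
Both $\E'(|M_n^{\alpha,\beta}(w)|^2)$ and $\E'(F_\beta^2)$ equal the energy of the measure $we_n^\alpha\mu$ for the kernel $\ee^{\beta^2K_n}$. In the variable $\xi'$ we have $F_\beta=U_{\sqrt{p-1}}F_{\beta_*}$. Nelson's inequality (\ref{A:nelson}) therefore gives
\[
\E'\big(|M_n^{\alpha,\beta}(w)|^p\big)\leq\big[\E'(F_\beta^2)\big]^{p/2}\leq\E'(F_{\beta_*}^p).
\]
The variable $F_{\beta_*}$ has the law of $M_n^r(w)$ with $r^2=\alpha^2+\beta_*^2\leq\gamma^2/p$. By (\ref{mainbound}) and monotonicity in the parameter, its $p$-th moment is at most $C_p$. The martingale is thus bounded in $L^p$. \hfill$\Box$

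\subsection{Directed polymers with general weights}

The partition of unity is not specific to Gaussian variables. Let $V$ be a countable set and let $\mu$ be any probability measure on the path space $T=V^\N$. Let $\eta(j,x)$, for $j\geq1$ and $x\in V$, be independent copies of a non-negative, non-constant variable $\eta$ of mean one. Set
\[
W_n:=\int\prod_{j\leq n}\eta(j,t_j)\,\mu(dt),\qquad N(s,t):=\#\{j:s_j=t_j\}.
\]
We say that {\it weak disorder} holds if $\P(W_\infty>0)>0$; see \cite{CSZ} for polymers on general graphs. The second moment shows that it holds if $\iint(\E\eta^2)^{N}d\nu\,d\nu<\infty$ for some probability measure $\nu\ll\mu$. Here is a converse.

\begin{theorem}\label{t:poly}
Put $\varepsilon:=\E((\eta-1)^+)\in(0,1)$. If weak disorder holds, there is a measurable set $B\subset T$ with $\mu(B)>0$ such that
\[
\int_B\int_B\Big(1+\frac{\varepsilon^2}{64}\Big)^{N(s,t)}\mu(ds)\mu(dt)<\infty .
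\]
\end{theorem}

Hence weak disorder holds for some non-constant environment if and only if some probability measure $\nu\ll\mu$ has exponential intersection tails, in the sense of \cite{BPP}.

\bigskip

\noindent{\it Proof of Theorem \ref{t:poly}.} We first reduce to two-valued weights. Independently at each site, attach to $\eta$ a sign $\sigma\in\{-1,1\}$ with $\E(\sigma\,|\,\eta)=\1_{\{\eta>1\}}-\P(\eta>1)$. Then $\sigma$ is uniform and $\E(\eta\,|\,\sigma)=1+\varepsilon\sigma$. Write
\[
e_n^\delta(t;\sigma):=\prod_{j\leq n}\big(1+\delta\sigma(j,t_j)\big),\qquad\widetilde W_n(\sigma):=\int e_n^\varepsilon(t;\sigma)\,\mu(dt).
\]
We have $\widetilde W_n=\E(W_n\,|\,\sigma)$, so $\E(\widetilde W_\infty)\geq\E(W_\infty)>0$ by Fatou's lemma. Let $\P_t$ now be the product law under which the signs at the sites $(j,t_j)$ have mean $\varepsilon$ and the others are uniform. The proof of (\ref{hformula}) applies without change and gives $\int\P_t(\sup_n\widetilde W_n<\infty)\mu(dt)>0$. There is thus an integer $m$ such that the set
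\[
B:=\Big\{t:\P_t\Big(\sup_n\widetilde W_n\leq m\Big)\geq\frac1m\Big\}
\]
has positive measure.

Fix $n$ and consider only the sites with $j\leq n$. Let $\theta:=1/8$. Obtain $\hat\sigma$ from $\sigma$ by keeping each sign with probability $\theta$ and otherwise resampling it uniformly. Put $G:=1/\widetilde W_n$, and let $\widehat\P_t$ be the law of $(\sigma,\hat\sigma)$ tilted by $e_n^\varepsilon(t;\hat\sigma)$. The function
\[
\psi(t):=\E\big(e_n^\varepsilon(t;\hat\sigma)G(\hat\sigma)\,\big|\,\sigma\big)=e_n^{\theta\varepsilon}(t;\sigma)\,\widehat\E_t\big(G(\hat\sigma)\,\big|\,\sigma\big)
\]
is a probability density on $T$. The Cauchy--Schwarz inequality for $\psi\mu$ gives
\begin{equation}\label{polyCS}
\E\Big(\Big(\int_Be_n^{\theta\varepsilon}\,d\mu\Big)^2\Big)\leq\int_B\widehat\E_t\left(\frac1{\widehat\E_t(G(\hat\sigma)\,|\,\sigma)}\right)\mu(dt).
\end{equation}

Under $\widehat\P_t$ the sites are independent and $\hat\sigma$ has law $\P_t$. At a given site, let $\pi(y)=(1+\delta y)/2$ be the law of $\hat\sigma$, where $\delta\in\{0,\varepsilon\}$. At that site,
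\[
\widehat\P_t(\hat\sigma=y\,|\,\sigma=x)=\frac{1+\theta xy}{1+\theta\delta x}\,\pi(y)\geq\frac34\pi(y).
\]
This transition probability can therefore be written as $\frac34\pi(y)+\frac14q(x,y)$ for a Markov kernel $q$. So we may first draw $\sigma^*$ from $q(\sigma,\cdot)$, and then obtain $\hat\sigma$ by keeping $\sigma^*$ with probability $1/4$ and otherwise resampling from $\pi$. Since $\hat\sigma$ has law $\pi$, so does $\sigma^*$.

Do this at every site, and let $S$ be the corresponding resampling operator for $\P_t$. Then $\widehat\E_t(G(\hat\sigma)\,|\,\sigma)=\widehat\E_t(SG(\sigma^*)\,|\,\sigma)$. By Jensen's inequality and (\ref{A:MOS}), for $t\in B$ the integrand in (\ref{polyCS}) is at most
\[
\E_t\big(1/SG\big)\leq\big(\E_t\sqrt G\big)^{-2}\leq m^3 .
\]
The left-hand side of (\ref{polyCS}) equals
\[
\int_B\int_B(1+\theta^2\varepsilon^2)^{\#\{j\leq n:\,s_j=t_j\}}\mu(ds)\mu(dt).
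\]
Letting $n\to\infty$ completes the proof. \hfill$\Box$

\appendix
\section*{Appendix: Technical box}
\addcontentsline{toc}{section}{Appendix: Technical box}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

This appendix states the known inequalities used above.

\subsection*{A\quad Gaussian measures}

Let $A\subset\Omega$ be a Borel set and let $h\in\ell^2$. The Cameron--Martin formula and the Neyman--Pearson lemma show that, for a given value of $\P(A)$, a half-space minimises $\P(\xi+h\in A)$. That is,
\begin{equation}\label{A:shift}
\P(\xi+h\in A)\geq\Phi\big(\Phi^{-1}(\P(A))-|h|\big).
\end{equation}
Let $B,B'\subset\Omega$ be Borel sets with $\P(B)\geq1/2$, and suppose that $B'$ contains $b+h$ whenever $b\in B$, $h\in\ell^2$ and $|h|\leq r$. The isoperimetric inequality \cite{Bor75,SuT} states that
\begin{equation}\label{A:iso}
\P(B')\geq\Phi(r).
\end{equation}
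Let $\nu$ be a Gaussian measure, not necessarily centred, on a separable Banach space. If $\theta\in(0,1)$ and the Borel sets $A,B,D$ satisfy $\theta A+(1-\theta)B\subset D$, then \cite{Bor74}
\begin{equation}\label{A:logconc}
\nu(D)\geq\nu(A)^\theta\nu(B)^{1-\theta}.
\end{equation}

\subsection*{B\quad Hypercontractive inequalities}

For $G\geq0$ and $r\neq0$, write $\|G\|_r:=[\E(G^r)]^{1/r}$. Nelson's inequality \cite{Nel} gives
\begin{equation}\label{A:nelson}
\|U_{\sqrt{p-1}}\,G\|_2\leq\|G\|_p,\qquad1<p\leq2 .
\end{equation}
Borell's reverse inequality \cite{Bor82} states that, for non-zero exponents $s<r<1$,
\begin{equation}\label{A:rev}
\|U_\rho G\|_s\geq\|G\|_r\qquad\text{whenever }\rho^2\leq\frac{1-r}{1-s}.
\end{equation}
Finally, consider a finite product of finite probability spaces. Let $S_\kappa$ be the Markov operator which, independently in each coordinate, keeps the value with probability $\kappa$ and otherwise resamples it. Mossel, Oleszkiewicz and Sen \cite{MOS} proved that $\|S_\kappa G\|_s\geq\|G\|_r$ for $G>0$, $s<r<1$ and $\kappa\leq(1-r)/(1-s)$. With $s=-1$, $r=1/2$ and $S=S_{1/4}$, this reads
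\begin{equation}\label{A:MOS}
\E\big(1/SG\big)\leq\big(\E\sqrt G\big)^{-2}.
\end{equation}
In Theorem \ref{t:poly} the product is countable and $G$ lies between two positive constants. That case follows by conditioning on finitely many coordinates, which commutes with $S$, and passing to the limit.

\end{document}
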